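\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amssymb,hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\ja}[1]{\langle #1\rangle}
\newcommand{\n}[1]{\lVert #1\rVert}
\newcommand{\ls}{\lesssim}
\newcommand{\lap}{\lessapprox}
\newcommand{\eps}{\varepsilon}
\newcommand{\cN}{\mathcal N}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cI}{\mathcal I}
\newcommand{\cK}{\mathcal K}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cR}{\mathcal R}
\newcommand{\cV}{\mathcal V}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\begin{document}

\title[Solitary gravity waves in deep water]
{Existence of three-dimensional solitary gravity waves in deep water}
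\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct three-dimensional irrotational solitary waves on
infinitely deep water without surface tension. The free surface,
velocity potential and velocity decay like the inverse square root of
the distance. Thus the conjecture that deep water carries no solitary
gravity waves, recently confirmed for square-integrable waves, is false
if one only asks that the fluid come to rest at infinity. The waves have
small amplitude and infinite energy. After normalization they
approximate every symmetric superposition of linear Kelvin waves with
integrable density.
\end{abstract}
\maketitle

\section{Introduction}

We study steady waves on an incompressible, inviscid and irrotational
fluid of infinite depth. The pressure is constant on the free surface,
so that gravity is the only restoring force. Such a wave is
\emph{solitary} if the surface flattens and the fluid comes to rest at
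infinity, in every direction.

When surface tension acts together with gravity, deep-water solitary
waves exist in both two \cite{IK} and three \cite{BGW} dimensions. With
gravity alone they have been conjectured not to exist in any dimension;
see Wheeler \cite{Wheeler}, whose formulation we use. In two dimensions
nonexistence was proved by Hur \cite{Hur} for algebraically decaying
waves, and by Ifrim and Tataru \cite{IT} under much weaker hypotheses.
In three dimensions Craig \cite{Craig} excluded waves of one sign, and
small localized waves are excluded by dispersive estimates for the
evolution problem \cite{GMS}. Wheeler \cite{Wheeler} showed that a
sufficiently localized wave would have a dipole far field, zero excess
mass and infinite angular momentum. Very recently Lokharu and Nilsson
\cite{LN} ruled out all nontrivial waves whose surface lies in
$H^1\cap W^{1,\infty}$ and whose potential lies in $H^1\cap L^\infty$.

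Each of these three-dimensional results assumes a sign or some
quantitative localization. In this paper we show that without such an
assumption the conjecture fails: \emph{three-dimensional solitary
gravity waves exist on deep water}. They decay like the inverse square
root of the distance. To leading order they consist of a Kelvin wake
\cite{Kelvin} together with its mirror image upstream, with no ship or
other forcing in between.

To our knowledge these are the first steady irrotational gravity waves
which decay in all horizontal directions. The genuinely
three-dimensional waves constructed by Iooss and Plotnikov \cite{IoP}
are doubly periodic. The closest analogues of our waves are the slowly
decaying solutions of nonlinear Helmholtz equations
\cite{Gut,EW,GHSZ}. The methods used there do not apply, since our
problem loses derivatives, the nonlinearity is of long range, and the
dispersion curve is unbounded and has inflection points.

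We treat the coordinate along the direction of travel as time. The
problem then resembles the global Cauchy problem for two-dimensional
gravity waves \cite{IP,AD}, although it is nonlocal in time. We borrow
paralinearization \cite{AM,ABZ,DIPP}, normal forms and their quasilinear
versions \cite{Shatah,AD,HIT}, space-time resonances \cite{GMS}, and the
use of a slowly growing weighted norm together with a uniform bound on
the Fourier transform \cite{HN,IT2}. The new difficulty comes from the
inflection points, which produce the caustics at the edge of the Kelvin
wedge. A general linear wave decays there with exponent $1/3$, too
slowly for any perturbative argument, and so we require the wave to
radiate nothing along the caustics. We first enforce this with a scalar
control, and prove that the cancellation survives all nonlinear
interactions. To leading order the control is a cubic form in the linear
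wave. Stokes's correction to the dispersion relation forces this form to
change sign, and a connectedness argument then removes the control.

Section~\ref{sec:results} contains the main theorem, and
Section~\ref{sec:proof} deduces it from three propositions. After
studying the resonances in Section~\ref{sec:res}, we prove the a priori
estimate in Section~\ref{sec:apriori} and compute the control in
Section~\ref{sec:control}. The reduction to a scalar equation is carried
out in Appendix~\ref{sec:app}.

\section{Results}\label{sec:results}

Write $X=(x,y)$ for the horizontal variables, $z$ for the vertical one,
and $\ja X=(1+|X|^2)^{1/2}$. By scaling and rotating we may assume that
gravity equals $1$ and that the wave travels with unit speed in the
negative $x$-direction. In coordinates moving with the wave, the fluid
occupies $\Omega=\{z<\eta(X)\}$. The potential $\varphi$ of the velocity
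in the rest frame satisfies
\begin{subequations}\label{ww}
\begin{alignat}{2}
\Delta\varphi&=0&\quad&\text{in }\Omega,\\
\varphi_z-\nabla\eta\cdot\nabla_X\varphi&=\eta_x&&\text{on }z=\eta,\\
\varphi_x+\tfrac12|\nabla\varphi|^2+\eta&=0&&\text{on }z=\eta,\\
\eta,\ \varphi,\ \nabla\varphi&\to0&&\text{at infinity}.
\end{alignat}
\end{subequations}
A plane wave with wave vector $k=(k_x,\xi)\ne0$ solves the linearized
equations when $k_x^2=|k|$, that is, when $k_x=\pm\omega(\xi)$ with
\[
\omega(\xi)=\Big(\frac{1+\sqrt{1+4\xi^2}}2\Big)^{1/2}.
\]
Each real even $b\in L^1(\R)$ therefore gives a linear wave
\[
\eta_b(x,y)=\int_\R\cos(\omega(\xi)x)\cos(\xi y)\,b(\xi)\,d\xi .
\]

\begin{theorem}\label{thm}
Let $b\in L^1(\R)$ be real, even and nonzero, let $n_0\ge2$ be an
integer, and let $\kappa>0$. There is a constant $C$ such that, for
every sufficiently small $\eps>0$, problem \eqref{ww} has a solution
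$\eta\in C^{n_0}(\R^2)$, $\varphi\in C^{n_0}(\overline\Omega)$ with
$\eta$ even in $x$ and in $y$, and
\begin{gather}
\sup_{\R^2}|\eta-\eps\eta_b|\le\kappa\eps,\label{close}\\
|\eta|\le C\eps\ja X^{-1/2},\qquad
|\varphi|+|\nabla\varphi|\le C\eps\ja{(X,z)}^{-1/2},\label{decay}\\
C^{-1}\eps^2R\le\int_{|x|<R}\eta^2\,dX\le C\eps^2R
\quad\text{for all large }R.\label{mass}
\end{gather}
In particular, nontrivial solitary gravity waves exist in three
dimensions and infinite depth, at every nonzero speed.
\end{theorem}

By \eqref{mass} the energy is infinite, in agreement with \cite{LN}, and
the exponent $1/2$ in the bound for $\eta$ cannot be improved for these
waves. In particular they do not have the dipole asymptotics of
\cite{Wheeler}. The threshold for $\eps$ depends on $n_0$, and we do not
claim that the waves are $C^\infty$.

\section{Proof of Theorem~\ref{thm}}\label{sec:proof}

Let $\chi$ be a smooth even cutoff, equal to $1$ on $[-1,1]$ and
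supported in $[-2,2]$. We normalize Fourier transforms by
$f=\int e^{i\xi y}\hat f\,d\xi$. In exponents, $c$ and $C$ denote
absolute positive constants. We fix a small $\theta>0$, a large $s$,
then $\delta_2\gg\delta_1\gg\delta_0>0$, and then a large $N$, each in
terms of those before it.

\subsection{A scalar equation}
Let $\Delta_\lambda$, $\lambda=1,2,4,\dots$, be Littlewood--Paley
projections in $X$, and set
\[
\n f_{E^s_a}=\sup_{\lambda,X}\lambda^s\ja x^a|\Delta_\lambda f|,\qquad
\n f_{F^s_a}=\sup_{\lambda,x}\lambda^s\ja x^a
\Big\|\Big(1+\frac{|y|}{\ja x}\Big)\Delta_\lambda f\Big\|_{L^2_y}.
\]
As in \cite{DIPP} we use the Weyl paradifferential operators
\[
\widehat{T_\sigma f}(k)=\int\chi\Big(\frac{100|k-k'|}{|k+k'|}\Big)
(1-\chi)\Big(\frac{|k+k'|}{10}\Big)
\hat\sigma\Big(k-k',\frac{k+k'}2\Big)\hat f(k')\,dk',
\]
which are symmetric on $L^2(\R^2)$ when $\sigma$ is real. The usual
rules for products, composition and paradifferential operators are
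proved with H\"older's inequality and convolutions with rapidly
decreasing kernels. They therefore hold in these spaces, with the decay
indices $a$ adding under multiplication.

A translation-invariant quadratic operator in $(U,\bar U)$ has
\emph{order zero} if its symbols are smooth with polynomially bounded
derivatives and, where one input frequency is much larger than the
other, are symbols of order zero in the larger frequency with bounds
polynomial in the smaller.

Choose a smooth radial $\Lambda(k)>0$ with $\Lambda^2=|k|$ for
$|k|\ge3/4$, $\Lambda^2\ge\max(|k|,1/2)$ and
$0\le\partial_{|k|}\Lambda^2\le1$. Then $|\nabla\Lambda|\le2^{-1/2}$, and
hence
\begin{equation}\label{q}
k_x+\Lambda(k)=q(k)\,(k_x+\omega(\xi)),\qquad \tfrac14\le q\le2,
\end{equation}
where $q$ has bounded derivatives.

\begin{proposition}\label{prop:red}
For complex functions $U$ with
$\n U_{E^s_{1/2}}+\n U_{F^N_{-\delta_0}}\ls\eps_1\ll1$ there is a
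translation-invariant nonlinearity $\cN(U)$ with these properties.
\begin{itemize}
\item[(a)] Suppose that
\begin{equation}\label{scalar}
(\partial_x+i\Lambda(D))U=\cN(U)
\end{equation}
and that $U$ is $O(\eps_1\ja X^{-1/2})$ together with ten derivatives.
Then \eqref{ww} has a $C^{N-3}$ solution satisfying \eqref{decay} with
$\eps_1$ in place of $\eps$, and $\eta-\re U=O(\eps_1^2)$ in
$E^1_1\cap F^1_{1/2-\delta_0}$.
\item[(b)] $\cN(U)=-iT_\sigma U+R_2(U,U)+R_3$, where $R_2$ has order
zero and $R_3=O(\eps_1^3)$ in $F^N_{1-\delta_0}$. The symbol $\sigma$ is
real, and is the sum of a term $V(X)\cdot k$ and a term homogeneous of
degree $1/2$ in $k$. Its part $\sigma_1$ linear in $(U,\bar U)$ is given
by smooth classical multipliers, and $\sigma-\sigma_1=O(\eps_1^2)$ in
$E^{s-3}_1$, smoothly in $k$ on $|k|=1$.
\item[(c)] $\cN$ is continuous for uniform convergence. It commutes with
$U\mapsto U(x,-y)$ and anticommutes with $U\mapsto\bar U(-x,y)$, and
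these maps act on $\eta$ as reflections. Moreover $\cN(U)=O(\eps_1^2)$
in $E^{s-C}_1$, and
\begin{equation}\label{L1}
\n{\ja y^2\Delta_\lambda\cN(U)}_{L^1_y}\ls\eps_1^2\lambda^{-s}\ja x^3 .
\end{equation}
\end{itemize}
\end{proposition}

\subsection{A truncated problem with a control}
From now on we write $t=x$ and
\[
L=\partial_t+i\omega(D_y),\qquad J=y-t\omega'(D_y),\qquad[L,J]=0.
\]
The group velocity $\omega'$ attains its maximum $v_0=1/\sqrt8$ at the
\emph{caustic frequency} $\xi_0=\sqrt3/2$, where
$\omega=\omega_0=\sqrt{3/2}$. Put
\[
P_\rho=\chi((D_y-\xi_0)/\rho),\qquad
\mathrm d(\xi)=\min\big(1,\big||\xi|-\xi_0\big|\big).
\]
Let $\mathcal D$ be the space of real even functions in
$C_c^\infty(\R\setminus\{\pm\xi_0\})$. Fix real even functions
$e_0\in C_c^\infty(\R)$ and $\vartheta\in C_c^\infty(-1,1)$ with
$e_0(\xi_0)=\int_0^1\vartheta=1$. Given $b\in\mathcal D$ and a forcing
$G$ with $G(t,y)=G(t,-y)=-\bar G(-t,y)$, define
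\begin{equation}\label{duhamel}
\begin{gathered}
e^{it\omega}\hat U(t,\xi)=\eps b
+\Big(\beta_1+i\beta_2\int_0^t\vartheta\Big)e_0
+\int_0^te^{it'\omega}\hat G(t',\xi)\,dt',\\
\beta=\beta_1+i\beta_2=-\int_0^\infty e^{it\omega_0}\hat G(t,\xi_0)\,dt .
\end{gathered}
\end{equation}
Then $U(t,y)=U(t,-y)=\bar U(-t,y)$, and $\hat U(t,\pm\xi_0)\to0$ as
$|t|\to\infty$. The number $\beta_1$ only changes the data at $t=0$. The
number $\beta_2$ is the control: $LU=G$ exactly when $\beta_2=0$. For
$\tau\in[0,1]$ and $T_*\ge\eps^{-4}$ we consider the equation
\begin{equation}\label{trunc}
G=\tau\,q(D)^{-1}\cP^*\cN(\cP U),\qquad\cP=\chi(t/T_*)\,\chi(|D|/T_*).
\end{equation}

In Section~\ref{sec:res} we remove the quadratic terms from $LU$ by a
substitution $w=U-\cB(U,U)$. The operator $\cB$ has a smooth symbol,
respects the symmetries, and for fixed $T_*$ decays rapidly in $t$. Let
$\n U_*$ be the least $\eps_1$ such that, for all $t$, all $0<\rho\le1$
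and all $\ja t^{-1/3}\le r\le1$,
\begin{subequations}\label{boot}
\begin{gather}
\n U_{F^N_{-\delta_0}}\le\eps_1,\label{bN}\\
\n{Jw(t)}_2\le\eps_1\ja t^{\delta_1},\label{bJ}\\
\n{P_\rho Jw(t)}_2\le\eps_1\rho^{6\theta/5}\ja t^{\delta_2},\label{bW}\\
|\hat w(t,\xi)|\le\eps_1(\mathrm d(\xi)+\ja t^{-1/3})^{1/2+\theta},
\label{bZ}\\
\n U_{E^s_{1/2}}\le\eps_1,\qquad
\n{P_rw(t)}_\infty\le\eps_1r^\theta\ja t^{-1/2}.\label{bP}
\end{gather}
\end{subequations}
In the next two statements, constants and errors are uniform in $T_*$
and for $b$ in any fixed line segment in $\mathcal D$.

\begin{proposition}\label{prop:apriori}
If $K$ is large and then $\eps$ is small, every solution of
\eqref{duhamel}--\eqref{trunc} with $\tau\in[0,1]$ and
$\n U_*\le K\eps$ satisfies $\n U_*\le K\eps/2$. Moreover
$\beta=o(\eps)$, and $\n{\hat w(t)}_2=\eps\n b_2+o(\eps)$ uniformly in
$t$.
\end{proposition}

\begin{proposition}\label{prop:control}
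There is a real cubic form $\cC$ on $\mathcal D$ such that these
solutions satisfy $\beta_2=\eps^3\cC(b)+o(\eps^3)$ when $\tau=1$. For
every $b\in\mathcal D$ there are $b'\in\mathcal D$, arbitrarily small in
$L^1$ and with support disjoint from that of $b$, such that
$\cC(b+b')\,\cC(b-b')<0$.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm}]
By density we may assume $b\in\mathcal D$. Take $b'$ from
Proposition~\ref{prop:control} with $\n{b'}_1<\kappa/2$, and use
$b_\nu=b+\nu b'$, $\nu\in[-1,1]$, in \eqref{duhamel}.

Fix $\eps$ and $T_*$. Consider the real Banach space of functions $G$
with the above symmetries, spectrum in $|k|\le2T_*$, and
$\ja t^{10}\ja y^{3/2}G\in L^2(\R^2)$. For such $G$ the function
$e^{it\omega}\hat U$ has bounded support in $\xi$, is bounded in
$H^{3/2}_\xi$, and is $O(\ja t^{-5})$ at $\pm\xi_0$. By the linear
estimate \eqref{vdc} below, $\n U_*$ is finite and depends continuously
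on $(G,\tau,\nu)$. On the set $\n U_*\le K\eps$ the right-hand side of
\eqref{trunc} has relatively compact range, by \eqref{L1} and the
cutoffs, and it is continuous. It has no fixed point with
$\n U_*=K\eps$. When $\tau=0$ its only fixed point is $G=0$, for which
$\n U_*<K\eps$ if $K$ is large. The Leray--Schauder degree is therefore
$1$ for all $(\tau,\nu)$, and for $\tau=1$ there is a connected set of
solutions meeting both $\nu=-1$ and $\nu=1$ \cite{LS}. By
Proposition~\ref{prop:control}, one of them has $\beta_2=0$.

Interpolating between \eqref{bN} and \eqref{bJ} shows that $Jw$ is
$O(\eps\ja t^{1/2})$ pointwise. By \eqref{bP}, so is
$yw=Jw+t\omega'(D_y)w$, and hence $w=O(\eps\ja X^{-1/2})$. Also
\[
|U|\ls\eps\min\big(\ja t^{-1/2},\ja t^{1+\delta_0}|y|^{-1}\big)
\ls\eps\ja X^{-1/4},
\]
so that $\cB(U,U)=O(\eps^2\ja X^{-1/2})$. The same applies to
derivatives. Thus $U=O(\eps\ja X^{-1/2})$ with ten derivatives,
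uniformly in $T_*$.

Now let $T_*\to\infty$. Along a subsequence, $\nu$ converges and $U$
converges uniformly to a solution of \eqref{scalar}.
Proposition~\ref{prop:red} yields a solution of \eqref{ww} satisfying
\eqref{decay}. By \eqref{duhamel}, $\re U-\eps\eta_{b_\nu}=o(\eps)$
uniformly for bounded $t$. Both terms are $O(\eps\ja t^{-1/2})$, which
gives \eqref{close}. Finally, $\eta-\re w=O(\eps^2\ja t^{-1/3})$ in
$L^2_y$, and
\[
2\int(\re w)^2dy=\n w_2^2+\re\int w^2dy,\quad
\frac d{dt}\int w\,\omega(D_y)^{-1}w\,dy
=-2i\int w^2dy+O(\eps^2\ja t^{-1/2}),
\]
the second by \eqref{Lw} below. Integrating in $t$ and using
Proposition~\ref{prop:apriori} gives \eqref{mass}.
\end{proof}

\section{Resonances and multilinear estimates}\label{sec:res}

\subsection{Resonances}
Consider $n$ input frequencies $\xi_j$ with signs $\iota_j=\pm$, and put
\[
\xi=\sum\iota_j\xi_j,\quad
\Phi=\omega(\xi)-\sum\iota_j\omega(\xi_j),\quad
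v_j=\omega'(\xi_j),\quad v=\omega'(\xi).
\]
A cubic interaction with exactly one minus sign is called
\emph{resonant}, and is always ordered as $(+,-,+)$. The \emph{caustic
triples} are $\pm(\xi_0,\xi_0,\xi_0)$.

\begin{lemma}\label{lem:geo}
\leavevmode
\begin{itemize}
\item[(i)] $|\Phi|\gtrsim1$ for quadratic and for nonresonant cubic
interactions.
\item[(ii)] In the resonant case, $v_1=v_2$ and $\Phi=0$ imply
$\xi_2\in\{\xi_1,\xi_3\}$.
\item[(iii)] In the resonant case the set
$\{v_1=v_3,\ \Phi=0,\ \xi=\xi_0\}$ is finite. For odd $n$ the set
$\{v_1=\dots=v_n,\ \xi=\xi_0\}$ is finite.
\item[(iv)] For $n=4$ the set $\{v_1=\dots=v_4,\ \Phi=0\}$ is finite. At
each of its points $v\ne v_1$ and $\xi\ne\pm\xi_0$, and
$(v_2-v_1,v_3-v_1,v_4-v_1,\Phi)$ are local coordinates.
\item[(v)] In the resonant case let $\zeta_j=\xi_j-\xi_0$,
$u=\zeta_1+\zeta_3$ and $p=\zeta_1\zeta_3$. There are constants
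$\alpha,\gamma\ne0$ such that
\begin{align*}
\Phi&=(\xi_1-\xi_2)(\xi_3-\xi_2)(3\alpha u+O(|\zeta|^2)),\\
v_1-v_3&=(\xi_1-\xi_3)(3\alpha u-4\gamma p+O(u^2+|\zeta|^3)),\\
\Phi&=p\,(3\alpha u-2\gamma p+O(u^2+|\zeta|^3))\quad\text{if }\xi=\xi_0.
\end{align*}
\end{itemize}
\end{lemma}

\begin{proof}
Put $k(\xi)=(-\omega(\xi),\xi)$, so that
$\omega(\xi)=|k(\xi)|^{1/2}=\Lambda(k(\xi))$. From
$\Lambda(k+k')^2\le\Lambda(k)^2+\Lambda(k')^2$ we get
$\Lambda(k+k')\le\Lambda(k)+\Lambda(k')-1/3$. Together with \eqref{q},
evaluated at $\sum\iota_jk(\xi_j)$, this gives (i).

The dispersion curve has the parametrization
\[
\omega=\sqrt{1+a^2},\qquad\xi=a\sqrt{1+a^2},\qquad\omega'=a/(1+2a^2).
\]
Thus $\omega'$ takes the values $0,\pm v_0$ once. It takes every other
value in $(-v_0,v_0)$ twice, at points with $|\xi_-|<\xi_0<|\xi_+|$ and
$a_-a_+=1/2$. If $v_1=v_2$ and $\xi_1\ne\xi_2$, the interval between
$\xi_1$ and $\xi_2$ is a superlevel or sublevel set of $\omega'$. No
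other interval of the same length carries the same integral of
$\omega'$. Since $\xi-\xi_3=\xi_1-\xi_2$ and
$\Phi=\int_{\xi_3}^\xi\omega'-\int_{\xi_2}^{\xi_1}\omega'$, we obtain
(ii).

For (iii), note that an analytic semi-algebraic function on an interval
has finitely many zeros unless it vanishes identically. With
$\xi=\xi_0$, we have $\Phi\to-\infty$ along $\xi_1=\xi_3\to\infty$, and
$\Phi\to\omega_0-1$ along $\{\xi_1,\xi_3\}=\{\xi_-,\xi_+\}$ as
$v_1\to0$. Likewise $j\xi_-+l\xi_+$ is not constant when $j+l$ is odd.

In (iv) we may assume $v_1\ge0$. We have $k(\xi)=jk(\xi_-)+lk(\xi_+)$
with $|j|+|l|\in\{0,2,4\}$, where $l=0$ if all the $\xi_j$ coincide.
Since $|k|^{1/2}$ is strictly subadditive, no point of the curve is a
sum of two or more points of the curve. Hence $(j,l)$ is $(3,-1)$,
$(-1,3)$ or $(-2,2)$. The vectors $k(\xi_\pm)$ are linearly independent,
so $\xi\ne\xi_\pm$ and $v\ne v_1$. Along $v_1=\dots=v_4$ we have
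\[
d\Phi/dv_1=(v-v_1)\big(j/\omega''(\xi_-)+l/\omega''(\xi_+)\big)\ne0,
\]
which gives the local coordinates and the finiteness. Suppose that
$\xi=\pm\xi_0$. The case $(-1,3)$ gives $\omega_0\ge2\omega_0$, and the
case $(-2,2)$ gives $\sqrt2=\omega_0/\xi_0\le v_0$. The case $(3,-1)$
gives $\omega(\xi_+)\ge3-\omega_0>1.77$, so that $\xi_+>2.5$,
$\xi_-<0.38$ and $\xi<-1.3$. All three are impossible.

Finally, (v) is Taylor's formula with $\alpha=\omega'''(\xi_0)/6\ne0$
and $\gamma=\omega''''(\xi_0)/24$. Since $\xi$ has positive second
derivative as a function of $\log a$, we have
$\xi_-+\xi_+-2\xi_0\asymp(\xi_+-\xi_-)^2$ near $\xi_0$. The formula for
$v_1-v_3$ then shows that $\gamma\ne0$.
\end{proof}

We shall use the {\L}ojasiewicz inequality \cite[Section~2.6]{BCR}: if
$F$ is continuous and semi-algebraic on a closed semi-algebraic set,
with zero set $\mathcal Z$, then
$|F(p)|\gtrsim\min(1,\operatorname{dist}(p,\mathcal Z))^C\ja p^{-C}$.

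\subsection{The normal form}
For the rest of the paper, except in the appendix, $U$ solves
\eqref{duhamel}--\eqref{trunc} and satisfies \eqref{boot} with
$\eps_1=K\eps$. Implicit constants do not depend on $K$, $\eps$, $\tau$
or $T_*$. By \eqref{L1}, \eqref{duhamel} and \eqref{bZ} we have
$|\beta|\ls\eps_1t^{-1/6}+\eps_1^2t^C$ for every $t\ge1$, and so
\begin{equation}\label{beta}
|\beta|\ls\eps_1^{1+c}=o(\eps).
\end{equation}

By symmetry we only consider $t\ge0$, which we cover by dyadic slabs
$t\asymp T$. On a slab, $\n f_p$ denotes the supremum of
$\n{f(t)}_{L^p}$ over $t\asymp T$, and $A\lap B$ means
$A\ls T^{C\delta_1}B$. With $f^+=f$ and $f^-=\bar f$, define
\[
M[m](f_1,\dots,f_n)(X)=\int\cK(t;X_1,\dots,X_n)
\prod_jf_j^{\iota_j}(X-X_j)\,dX_1\cdots dX_n ,
\]
where $m=\int\cK e^{-i\sum\iota_jk_j\cdot X_j}$ is the symbol. Omitted
inputs are equal to $w$. Put
$|m|_l=\sup_t\int|\cK|\,|(X_1,\dots,X_n)|^l$. Then $M[m]$ obeys
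H\"older's inequality with constant $|m|_0$. We call $m$ \emph{regular}
if it is supported in $|k_j|\ls T^{\delta_0}$, its kernel decays rapidly
beyond distance $T^{3/5}$, and both $m$ and $T\partial_tm$ satisfy
\begin{equation}\label{regular}
|m|_0+|m|_1+T^{-3/5}|m|_2\ls T^{C\delta_0},\qquad
\Big|m\prod_j\chi(|k_j|/\lambda)\Big|_0\ls\lambda^C\quad(\lambda\ge1).
\end{equation}
Up to errors $O(T^{-100})$, which we ignore, such an operator only
involves points within distance $T^{2/3}$. Multiplying $m$ by a function
of $\xi_1,\dots,\xi_n$ introduces further translations in $y$ only.

Let $m_j'$ be the symbol obtained by inserting the factor $y_j-t_jv_j$
in the integral defining $m$, where $X_j=(t_j,y_j)$. Direct computation
gives
\begin{align}
LM[m]&=iM[m\Phi]+M[\partial_tm]+\textstyle\sum_jM[m](\dots,Lf_j,\dots),
\label{I1}\\
JM[m]&=M[m](\dots,Jf_j,\dots)+tM[m(v_j-v)]+M[m_j'],\label{I2}\\
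tM[m(v_i-v_j)]&=M[m](\dots,Jf_j,\dots)-M[m](\dots,Jf_i,\dots)
+M[m_j'-m_i'].\label{I3}
\end{align}
The following expansion is proved in the appendix.

\begin{lemma}\label{lem:exp}
On the slab $t\asymp T$, the terms of degree at least three in $\cN(U)$
are a sum of
\begin{itemize}
\item operators $M[m](U,\dots,U)$ of degrees $3$, $4$ and $5$ with
regular symbols;
\item operators $M[m](U,\ell)$ with smooth symbols having polynomially
bounded derivatives, where $\ell$ has spectrum in $|k|\ls T^{-3/5}$ and
$|\ell|+T^{3/5}|\nabla\ell|\ls\eps_1^2T^{-8/5}$;
\item a remainder which, multiplied by $1+|y|/T$, is
$O(\eps_1^3T^{-41/20})$ in $L^2_y$ together with $s-C$ derivatives.
\end{itemize}
The cubic symbols are purely imaginary.
\end{lemma}

The quadratic part of \eqref{trunc} is a sum of operators $M[m](U,U)$
with smooth symbols, polynomially bounded in frequency, such that
$\partial_t^jm=O(T_*^{-j}\ja{t/T_*}^{-100})$. Using
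Lemma~\ref{lem:geo}(i), let $\cB$ be the corresponding sum with symbols
$m/(i\Phi)-\partial_tm/(i\Phi)^2$, and put $w=U-\cB(U,U)$. By
\eqref{I1}, the only quadratic terms left in $Lw$ have symbols
$\partial_t^2m/(i\Phi)^2$. Since $T_*\ge\eps^{-4}$, they are
$O(\eps_1^3T^{-9/4})$ in the norm of the remainder above.
Proposition~\ref{prop:red} and \eqref{beta} now give
\begin{equation}\label{Lw}
\n{Lw}_{F^1_{1-\delta_0}}\ls\eps .
\end{equation}

\begin{lemma}\label{lem:nf}
For $t\ge0$,
\[
Lw=E+\sum_{T\gg1}(M_3+M_4+M_5+\cR).
\]
Here $E$ decays rapidly in $t$ and has size $|\beta_2|+\eps_1^3$, and
the other terms are supported in $t\asymp T$. Each $M_n$ is a sum of
operators $M[m](w,\dots,w)$ of degree $n$ with regular symbols. The
cubic symbols are imaginary up to errors with $|\cdot|_0\lap T^{-1}$.
Finally $\n\cR_2\ls\eps_1^3T^{-3/2}$, $\n\cR_\infty\ls\eps_1^3T^{-2}$,
and $J\cR$ is \emph{negligible}, meaning that it has the form
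\[
Lu_1+u_2,\qquad\n{u_1}_2+T\n{u_2}_2\ls\eps_1^3T^{-c}.
\]
\end{lemma}

\begin{proof}
Put the control and the first few slabs into $E$. On the other slabs,
apply Lemma~\ref{lem:exp} to $\cP U$ and substitute $U=w+\cB(U,U)$
repeatedly. Frequencies above $T^{\delta_0}$ can be discarded by
\eqref{bN}. Moving the real factors $\chi(t/T_*)$ out of a cubic
operator changes its symbol by $\lap T^{-1}$.

It remains to check that $JM[m](w,\ell)$ is negligible. If $\iota_1=+$,
use \eqref{I2} with $j=1$. The factor $v_1-v$ is divisible by the
frequency of $\ell$, so the result is $\lap T^{-6/5}$. If $\iota_1=-$,
divide $m$ by $i(\omega(\xi)+\omega(\xi_1))$ and argue as in \eqref{I1},
with $\partial_t\ell$ in place of $L\ell$. This gives
$\n{u_1}_2\lap T^{-3/5}$ and $\n{u_2}_2\lap T^{-6/5}$.
\end{proof}

In particular $\n{Lw}_\infty\ls\eps T^{-3/2+C\delta_0}$. Every bound on
a nonlinear term below carries a factor $\eps_1^3$, and every bound on
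its pairing with a fourth function carries $\eps_1^4$. We suppress these
factors.

\subsection{Three ways to gain decay}
Call $h$ \emph{slow} if $\n h_2\lap1$ and
\[
\n{e^{it\omega(D_y)}h(t)-e^{it'\omega(D_y)}h(t')}_{L^2}
\lap(|t-t'|/T)^{1/2}\qquad(t,t'\asymp T).
\]
For example, $w$ is slow. Let $m$ be one of the cubic symbols in
Lemma~\ref{lem:nf}, let $I$ be an interval in the slab, and for
$A=A(\xi_1,\xi_2,\xi_3)$ put
\[
\cI[A]=\int_I\ja{M[mA](f_1,f_2,f_3),h}_{L^2_y}\,dt .
\]
We assume that $f_i=f_j=w$ for two indices $i\ne j$, and that the
remaining input and $h$ are slow. Then $|\cI[A]|\lap|A|_0$. Here and
below, $A$ is understood to be cut off to $|\xi_j|\ls T^{\delta_0}$.

\begin{lemma}\label{lem:gain}
\leavevmode
\begin{itemize}
\item[(i)] $|\cI[A\Phi]|\lap(|A|_0|A\Phi|_0/T)^{1/2}$.
\item[(ii)] Suppose that, on the support of $A$, the sum
$\iota_i\xi_i+\iota_j\xi_j$ lies in an interval of length $O(\mu)$ and
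$\mathrm d(\xi_i)\ls r$, where $r\ge T^{-1/3}$. Then
\[
|\cI[A(v_i-v_j)]|\lap(\mu/T)^{1/2}
\big(|A|_0+r|(\partial_{\xi_i}-\iota_i\iota_j\partial_{\xi_j})A|_0\big).
\]
With $\mu=r=1$ this holds for every $A$.
\item[(iii)] In the resonant case, if $A$ is real and
$(f_1,f_2,f_3)=(w,w,h)$, then
\[
\big|\re\cI\big[A\,\chi((\xi_1-\xi_2)/\mu)\big]\big|
\lap(|A|_0+|A|_1)(\mu+T^{-1/3}).
\]
\end{itemize}
\end{lemma}

\begin{proof}
(i) We may assume that $d=|A|_0/(T|A\Phi|_0)\le1$. Average
$e^{it\omega(D_y)}h$ over times of length $dT$. This changes $h$ by
$\lap d^{1/2}$ and makes $\n{Lh}_2\lap d^{-1/2}T^{-1}$. Do the same with
the slow input. Then use \eqref{I1} and integrate by parts in $t$,
measuring $w$ and $Lw$ in $L^\infty$.

(ii) Use \eqref{I3}. The product of the translated inputs $i$ and $j$
has $L^2$ norm $\lap T^{-1/2}$ if it contains $Jw$, and $\lap rT^{-1/2}$
otherwise. Its spectrum may be cut to an interval of length $O(\mu)$, so
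Bernstein's inequality bounds it in $L^\infty$.

(iii) Put $\varpi_Y=\chi(D_y/\mu)(w(\cdot-Y)\bar w)$, with $w$ cut off
to $|\xi|\ls T^{\delta_0}$. Then $|\varpi_Y|\ls T^{-1}$, and
$|\nabla_X\varpi_Y|\lap(\mu+T^{-1})T^{-1}$ by the bound on $Lw$. If
$\cK$ is the kernel of $mA$, our operator is
$\int\cK\,\varpi_{X_1-X_2}(X-X_2)\,h(X-X_3)$. Up to the stated error we
may replace it by
\[
\int\cK_0(t;Y,X_3)\,\varpi_Y(X)\,h(X-X_3)\,dY\,dX_3,
\]
where $\cK_0$ is the kernel of $i\im(mA)$ restricted to $k_1=k_2$. Now
\[
\overline{\cK_0(t;Y,X_3)}=-\cK_0(t;-Y,-X_3),\qquad
\overline{\varpi_Y(X)}=\varpi_{-Y}(X-Y).
\]
So the conjugate of the pairing with $h$ equals its negative, except
that the arguments of $\varpi$, the time in $\cK_0$ and the interval $I$
are translated by $O(|Y|+|X_3|)$. Undoing these translations costs the
stated error.
\end{proof}

Suppose that $A$ has derivatives bounded by powers of $1/d$ and is
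supported in a fixed closed semi-algebraic set, at distance at least $d$
from the common zeros of $\Phi$ and $v_i-v_j$ in that set. Multiplying
and dividing by $\Phi^2+(v_i-v_j)^2$, we obtain from (i), (ii) and the
{\L}ojasiewicz inequality that
\begin{equation}\label{loj}
|\cI[A]|\lap d^{-C}T^{-1/2}.
\end{equation}

\section{A priori estimates}\label{sec:apriori}

We prove Proposition~\ref{prop:apriori} by showing that each bound in
\eqref{boot} holds with $O(\eps)$ in place of $\eps_1$.

\subsection{High derivatives}
Put $\chi_*=\chi(t/T_*)$. Commutators with $\chi_*$ gain a factor
$\ja t^{-1}$. By Proposition~\ref{prop:red}(b), up to the control term,
\begin{equation}\label{para}
\mathcal LU:=(\partial_t+i\Lambda(D)+iT_{\sigma_*})U
=\chi_*^3R_*(U,U)+O(\eps_1^2)\quad\text{in }F^N_{1-\delta_0},
\end{equation}
where $\sigma_*=\tau\chi_*^2\chi(|k|/T_*)^2\sigma(\cP U)$ is real and
$R_*$ has order zero, uniformly in $T_*$. In the region
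$|k_x|\gtrsim|k|\gg1$ we can divide by $k_x+\Lambda(k)$, which shows
that this part of $U$ is $O(\eps)$ in $F^N_{-\delta_0}$. The bounded
frequencies are $O(\eps)$ by \eqref{Lw} and
$L(yw)=yLw+\omega'(D_y)w$. It remains to estimate $\Delta'U$, where
$\Delta'$ has symbol
$(\chi(\xi/\lambda)-\chi(2\xi/\lambda))\chi(k_x/\lambda)$ and
$\lambda\gg1$.

Applying $\Delta'$ to \eqref{para} produces the quadratic term
$\chi_*^3R_\lambda(U,U)$. Here $R_\lambda$ includes the quadratic part
of the commutator with $T_{\sigma_*}$, and again has order zero. Let
$B_\lambda$ be obtained by dividing its symbols by
$i(\Lambda(k)-\iota_1\Lambda(k_1)-\iota_2\Lambda(k_2))$, where $k$ is
the output frequency. This divisor is bounded away from zero. The
operator $B_\lambda$ has order zero, and it has order $-1/2$ when the
input of higher frequency is conjugated. Set
$U_\lambda=\Delta'U-\chi_*^3B_\lambda(U,U)$.

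The quadratic terms cancel in $\mathcal LU_\lambda$, apart from the one
containing $\chi_*'$. The cubic terms lose no derivatives. Indeed, when
the equation is used on an input whose frequency is lower than or
comparable to that of the other, the loss is absorbed by $E^s_{1/2}$.
When it is used on a much higher input, $T_{\sigma_*}$ enters through
its commutator with $B_\lambda(U,\cdot)$. The only exception is the part
of $\sigma_*$ of order $1/2$ when this input is conjugated, and then
$B_\lambda$ has order $-1/2$. Using \eqref{beta} for the control, we get
\[
\n{(1+|y|/\ja t)\mathcal LU_\lambda(t)}_{L^2}
\ls(\eps_1^2+|\beta|)\lambda^{-N}\ja t^{-1+\delta_0}.
\]
Since $U(0,\cdot)$ has bounded spectrum, the estimate for
$|k_x|\gtrsim|k|$ gives $\n{\ja yU_\lambda(0)}_{L^2}\ls\eps\lambda^{-N}$.

At frequency $\lambda$, the symmetric operator $\Lambda(D)+T_{\sigma_*}$
has a kernel bounded by
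$(\lambda^{1/2}+\eps_1\lambda)\lambda^2\ja{\lambda(X-X')}^{-10}$. Pair
$\mathcal LU_\lambda$ with $1_{[0,t]}U_\lambda$, and use this bound on
the commutator with $1_{[0,t]}$. For
$\mathcal M=\sup_t\ja t^{-\delta_0}\n{U_\lambda(t)}_{L^2}$ we find
\[
\mathcal M^2\ls\eps^2\lambda^{-2N}+\eps\lambda^{-N}\mathcal M
+(\lambda^{-1/2}+\eps_1)\mathcal M^2 ,
\]
so $\mathcal M\ls\eps\lambda^{-N}$. As $[\mathcal L,y]$ has order zero,
the same argument bounds $yU_\lambda$ by
$\eps\lambda^{-N}\ja t^{1+\delta_0}$. This improves \eqref{bN}.

\subsection{The weighted norm}
We apply $J$ to the equation in Lemma~\ref{lem:nf}.

\emph{Step 1: cubic and quintic terms.}
Let $r$ be either $1$ or a dyadic number with $T^{-1/3}\le r\ll1$. A
real function $A(\xi_1,\xi_2,\xi_3)$ has \emph{scale} $r<1$ if its
derivatives of order $l$ are $O(r^{-l})$ and it is supported at distance
$\asymp r$ from a caustic triple ($\ls r$ for the smallest $r$). It has
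\emph{scale} $1$ if its derivatives are polynomially bounded and, in the
resonant case, it vanishes near the caustic triples. We shall meet two
kinds of terms.
\begin{itemize}
\item A \emph{linear term} of scale $r$ is $M[mA]$ with one input equal
to $Jw$, where $m$ is a cubic symbol from Lemma~\ref{lem:nf} and $A$ has
scale $r$.
\item A \emph{pure term} of scale $r$ is $t^{(n-3)/2}r^{-1}M[m]$, of
degree $n=3$ or $5$, with $|m|_0\ls T^{C\delta_0}$ and
$|m|_1\ls rT^{2/3+C\delta_0}$, such that two of the inputs have
$\mathrm d(\xi_j)\ls r$.
\end{itemize}
By \eqref{bZ}, $\n{P_rw}_2\ls r^{1+\theta}$. With \eqref{bP} this shows
that a pure term $F$ satisfies
\begin{equation}\label{pure}
\n F_2\ls r^{2\theta}T^{-1+C\delta_0}.
\end{equation}
We claim that
\begin{equation}\label{dec}
J(M_3+M_5)=LW+\text{linear terms}+\text{pure terms}
+\text{negligible terms},
\end{equation}
where $W/t$ is a sum of pure terms.

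For $M_5$ this follows from \eqref{I2}. For resonant cubic terms we use
a partition of unity by functions $A_r$ of scale $r$. On the smallest
scale $t(v_1-v)=O(1/r)$, and \eqref{I2} suffices. For the other scales
put $d_j=(v_j-v_2)/(\xi_j-\xi_2)$, $j=1,3$, and
\[
\Sigma=d_1^2/r^2+d_3^2/r^2+\Phi^2/r^6 .
\]
By Lemma~\ref{lem:geo}(ii), $\Sigma$ vanishes only at the caustic
triples. Near them $d_j=3\alpha(\zeta_j+\zeta_2)+O(|\zeta|^2)$, and
Lemma~\ref{lem:geo}(v) gives $\Sigma\gtrsim1$ on the support of $A_r$.
Thus $A_r/\Sigma$ has scale $r$. Split $A_r=(A_r/\Sigma)\Sigma$ into
three pieces according to the terms of $\Sigma$.

On the first piece use \eqref{I2} with $j=3$. Since
\[
d_1(v-v_3)=(v_1-v_2)\,\frac{v-v_3}{\xi-\xi_3}
\]
and the last quotient is $O(r)$, \eqref{I3} turns the term containing
$t$ into linear and pure terms. The second piece is symmetric to the
first. On the third, \eqref{I2} leaves $tr^{-1}M[mA\Phi]$ with $A$ of
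scale $r$. By \eqref{I1} this is $L(-itr^{-1}M[mA])$, plus pure cubic
terms, plus terms with an input $Lw$. By Lemma~\ref{lem:nf}, the latter
are pure quintic terms up to errors $\lap T^{-3/2}$. Nonresonant cubic
terms are treated like the third piece, with $r=1$. This proves
\eqref{dec}.

\emph{Step 2: quartic terms.}
By \eqref{I2}, $JM_4$ is, up to negligible terms, a sum of terms
$F=tM[m]$ with $m$ regular. Away from the finite set in
Lemma~\ref{lem:geo}(iv) we divide by $\Phi^2+\sum(v_j-v_1)^2$, and
\eqref{I1} and \eqref{I3} show that $F$ is negligible. So let $m$ be
supported near a point of that set, at which $v_1=v_*$. We may also cut
off all $k_j$ to a bounded set, since the part of $w$ with
$|k_x+\omega|\ge1$ is $\lap T^{-1}$ in $L^2$.

Near this point $v_1-v_*$ is a smooth combination of $\Phi$ and the
$v_j-v_1$. With $Y=y-v_*t$, the identities \eqref{I1}--\eqref{I3}
therefore give
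\[
YF=LF_1+F_2,\qquad\n{F_1}_\infty\ls1,\qquad
\n{F_2}_2\ls T^{-1/2+\delta_1},
\]
where $F_1$ is $t^2$ times a quartic term. Put $\psi=Y/(T+Y^2)$. Let
$P$ be a smooth frequency cutoff in $y$, equal to $1$ on the spectrum of
$F$, with compact support on which $\omega'\ne v_*$ and
$\xi\ne\pm\xi_0$. Then
\[
F=LP(\psi F_1)+P(\psi F_2)+PF_3,\qquad
F_3=(1-Y\psi)F-[L,\psi]F_1 .
\]
The first term is negligible, since $\n\psi_2\ls T^{-1/4}$. The second
is $O(T^{-1+\delta_1})$ in $L^2$. In the commutator we may replace
$\omega$ by a compactly supported symbol, and then
$|F_3|\ls(T+Y^2)^{-1}$. The local smoothing estimate \cite{KPV}
\begin{equation}\label{kato}
\sup_Y\int_\R\big|(e^{-it\omega(D_y)}Pf)(Y+v_*t)\big|^2dt\ls\n f_{L^2}^2
\end{equation}
follows from Plancherel's theorem in $t$ whenever $\omega'\ne v_*$ on
the support of $P$. Its dual gives
$\n{\int_Ie^{it\omega(D_y)}PF_3\,dt}_{L^2}\ls(|I|/T)^{1/2}$.

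Let $g_4$ be the solution of $Lg_4=\sum P(\psi F_2+F_3)$ with
$g_4(0)=0$, the sum being over all slabs and all such points. Then
$\n{g_4(t)}_{L^2}\ls\ja t^{\delta_1}$, the function $g_4$ is slow, and
its spectrum in $y$ is bounded and stays away from $\pm\xi_0$.

\emph{Step 3: the energy estimate.}
We have obtained
\begin{equation}\label{g}
\begin{gathered}
Jw=g+g_4+W+O_{L^2}(T^{-c}),\\
Lg=JE+\text{linear terms}+\text{pure terms}+O_{L^2}(T^{-1-c}).
\end{gathered}
\end{equation}
In particular $\n{Lg}_2\lap T^{-1}$, so $g$ is slow. We estimate
$\re\int\ja{Lg,g}\,dt$. By \eqref{pure} and $\delta_0\ll\delta_1$, only
the linear terms need attention. Let $\xi_J$ be the frequency of their
input $Jw$.

Suppose first that $|\xi_J|$ is at most a large constant times the sum
of the other two $\ja{\xi_j}$. By \eqref{Lw}, the part of $Jw$ with
$|k_x+\omega|\ge1$ is $O(T^{\delta_0})$ in $L^2$, and contributes no
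more than a pure term. For the rest of $Jw$, the factor $\lambda^C$ in
\eqref{regular} is absorbed by the other two inputs through \eqref{bP}.
The term is then $O(r^\theta T^{-1+\delta_1})$ in $L^2$, which is
summable in $r$.

In the complementary region $r=1$ and $g_4$ does not contribute. We may
replace $Jw$ by $g$, at the cost of pure terms and $O(T^{-1-c})$. If the
interaction is nonresonant, or if $g$ is the conjugated input, then
$|\Phi|\gtrsim1$ and Lemma~\ref{lem:gain}(i) gains a power of $T$.
Otherwise we may assume that $g$ is the third input. We use
Lemma~\ref{lem:gain}(iii) where $|\xi_1-\xi_2|\ls d$, and \eqref{loj}
with Lemma~\ref{lem:geo}(ii) elsewhere. Taking for $d$ a small negative
power of $T$ gives $O(T^{-c})$.

Summing over the slabs and restoring the powers of $\eps_1$, we get
$\n{g(t)}_{L^2}\ls(\eps+\eps_1^2)\ja t^{\delta_1}$. This improves
\eqref{bJ}.

\subsection{The caustic frequency}
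We now improve \eqref{bW}. By \eqref{L1} and \eqref{duhamel},
\begin{equation}\label{crude}
\n{P_\rho Jw(t)}_{L^2}\ls\eps\rho^{1/2}\ja t^C .
\end{equation}
This suffices for $t\le t_1=\rho^{-a}$, where $a$ is a small absolute
constant. The improved \eqref{bJ} suffices if $\rho\gtrsim1$ or
$t\ge\rho^{-1/\delta_2}$. In the remaining range, the factors
$T^{C\delta_1}$ and the number of dyadic pieces are
$O(\rho^{-C\delta_1/\delta_2})$. We ignore them, and prove the bound
with exponent $5\theta/4$ instead of $6\theta/5$. Put
$\rho_1=\rho^{0.9}$. Since $\theta$ is small, any gain of a factor
$\rho_1^c$ or $T^{-c}$ is enough.

\emph{Step 1: pure terms.}
We claim that every pure term $F$ satisfies
\begin{equation}\label{purew}
\n{P_{\rho_1}F}_2\ls\rho^{5\theta/4}T^{-1}.
\end{equation}
For $r\le\rho_1^{0.8}$ this follows from \eqref{pure}. For larger $r$ we
decompose according to the distance $R$ from $(\xi_1,\dots,\xi_n)$ to
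$\pm(\xi_0,\dots,\xi_0)$. Let
$R_0=\max(\rho_1^{0.9},(T\rho_1^{0.95})^{-1/2})$, so that
$TR_0^3\ge\rho_1^{-0.05}$.

Consider $R\ls R_0$. If $R_0=\rho_1^{0.9}$, placing one input in $L^2$
gains $R_0/r\le\rho_1^{0.1}$. Otherwise, placing two inputs in $L^2$ and
using Bernstein's inequality gains
$(\rho_1TR_0^2)^{1/2}=\rho_1^{0.025}$. If $R_0\gtrsim1$, this last
argument applies to the whole term.

Consider next a dyadic $R$ with $R_0\le R\ll1$. The output lies within
$O(\rho_1)\ll R$ of $\xi_0$. As $n$ is odd, the numbers
$\mathrm d(\xi_j)$ cannot all be nearly equal, and so
$\sum(v_j-v_1)^2\gtrsim R^4$. Dividing by this sum and using \eqref{I3}
gains $(TrR^2)^{-1}+(TR^3)^{-1/3}\ls\rho_1^c$.

For $R\gtrsim1$ and $r\ll1$ the velocities are again separated, and the
same bound holds. Finally, for $R\gtrsim1$ and $r\gtrsim1$ we use the
second set in Lemma~\ref{lem:geo}(iii). Within distance $d$ of it,
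\eqref{bZ} gains $d^{1/2}$. Elsewhere, the {\L}ojasiewicz inequality and
\eqref{I3} gain $d^{-C}T^{-1/3}$. Taking for $d$ a small power of $\rho$
proves \eqref{purew}.

\emph{Step 2: localization.}
By \eqref{g} and \eqref{purew} it suffices to bound $P_\rho g$. Put
\[
S=\rho_1^{-1.1}=\rho^{-0.99},\qquad Q=(1-\chi(J/S))P_{\rho_1}.
\]
Since $J=e^{-it\omega(D_y)}ye^{it\omega(D_y)}$, Bernstein's inequality
gives $\n{P_\rho g}_2\ls\n{Qg}_2+(\rho S)^{1/2}\n g_2$. The operator $Q$
commutes with $L$, so
\[
\n{Qg(t)}_{L^2}^2=\n{Qg(t_1)}_{L^2}^2
+2\re\int_{t_1}^t\ja{Lg,h}\,dt',\qquad h=Q^*Qg .
\]
The function $h$ is slow and has spectrum in $|\xi-\xi_0|\le2\rho_1$.
The initial term is controlled by \eqref{crude} and \eqref{purew}. Once
more, only the linear terms in $Lg$ remain.

A linear term with $r\le\rho_1^{0.45}$ is
$O(r^{16\theta/5}T^{-1+\delta_2})$ in $L^2$ by \eqref{bW} and
\eqref{bP}, and $r^{16\theta/5}\le\rho^{5\theta/4}$. If
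$Tr^2\le\rho_1^{-0.95}$, we place two inputs in $L^2$ and gain
$(\rho_1Tr^2)^{1/2}\le\rho_1^{0.025}$. We may thus assume
\begin{equation}\label{range}
r^2\ge\rho_1^{0.9},\qquad Tr^2\ge\rho_1^{-0.95},\qquad
Tr^4\ge\rho_1^{-0.05}.
\end{equation}
By \eqref{purew} we may replace the input $Jw$ by the slow function
$g+g_4$. Nonresonant interactions are then covered by
Lemma~\ref{lem:gain}(i).

\emph{Step 3: the slow input is conjugated.}
Let $r<1$, and decompose dyadically into the regions
$|u|+r^2\asymp\mu$, where $r^2\le\mu\ls r$. By Lemma~\ref{lem:geo}(v),
and because $\gamma\ne0$ and $|\xi-\xi_0|\ll r^2$,
\[
\frac{|\Phi|}{r^2\mu}+\frac{|v_1-v_3|}{r\mu}\gtrsim1 .
\]
Without the absolute values, both quotients are uniformly smooth
functions of $u/\mu$, $(\zeta_1-\zeta_3)/r$ and $(\xi-\xi_0)/\rho_1$.
Lemma~\ref{lem:gain}(i) and (ii) therefore gain
$(Tr^2\mu)^{-1/2}\le\rho_1^{0.025}$.

Let $r=1$. By \eqref{loj} we need only consider the $d$-neighborhood of
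a point of the first set in Lemma~\ref{lem:geo}(iii), with $d$ a small
power of $\rho$. This point is not a caustic triple, so its velocity
$v_1=v_*$ differs from $v_0$. By \eqref{bJ} and \eqref{bP}, the first
input, cut off to this neighborhood, is pointwise
\[
\lap T^{-1/2}\Theta,\qquad\Theta=\ja{(y-v_*t)/(dT)}^{-1}.
\]
Divide the slab into intervals of length $d^{1/2}T$. On each of them,
$h$ is within $d^{1/4}$ in $L^2$ of a free wave to which \eqref{kato}
applies. Hence $\iint\Theta^2|h|^2\,dy\,dt\lap d^{1/2}T$, and
Cauchy--Schwarz gains $d^{1/4}$.

\emph{Step 4: the slow input is not conjugated.}
We may take it to be the third. Where $|\xi_1-\xi_2|\gtrsim r$, the
functions $\Phi$ and $v_1-v_2$ have no common zero with $\xi=\xi_0$, by
Lemma~\ref{lem:geo}(ii). For $r<1$, Lemma~\ref{lem:geo}(v) makes this
uniform: $|\Phi|/r^3+|v_1-v_2|/r^2\gtrsim1$. We gain as in Step~3. Where
$|\xi_1-\xi_2|\asymp\mu\ll r$ we have $|\Phi|\asymp r^2\mu$, because
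$v_0$ is a strict and nondegenerate maximum of $\omega'$.
Lemma~\ref{lem:gain}(i) then gains $(Tr^2\mu)^{-1/2}$. This disposes of
all
\[
\mu\ge\mu_0:=\rho_1^{-0.01}/(Tr^2).
\]
Note that $\mu_0\le\rho_1^{0.94}$.

In the part with $|\xi_1-\xi_2|\ls\mu_0$, the third input may be
replaced by $g'=P_{\rho_1^{0.9}}g$. It satisfies
\[
\n{g'(\cdot-X_3)-e^{-ik(\xi_0)\cdot X_3}g'}_2
\lap|X_3|(\rho_1^{0.9}+T^{-1}),
\]
and the first moment of the kernel in $X_3$ is $\lap1/r$. By
\eqref{range} we can therefore freeze $k_3$ at $k(\xi_0)$. The term
becomes $\cV g$, where the potential $\cV$ is bilinear in $(w,\bar w)$,
has spectrum in $|\xi|\ls\mu_0$, and satisfies
\[
|\cV|\lap T^{-1},\qquad|(y-v_0t)\cV|\lap r^2 .
\]
The second bound follows by writing
$y-v_0t=J+t(\omega'(D_y)-v_0)$ on the first input, since
$1/\mu_0\le Tr^2$.

If $Tr^2\le\rho_1^{-1.05}$, then
\[
T\n{Q\cV g}_2\ls TS^{-1}\n{JP_{\rho_1}\cV g}_2
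\lap S^{-1}(Tr^2+\rho_1^{-1})\ls\rho_1^{0.05}.
\]
Otherwise we commute $Q$ with $\cV$. Using
$[J,\cV]=-t[\omega'(D_y),\cV]$ and \eqref{range},
\[
T\n{[Q,\cV]}_{L^2\to L^2}\lap\mu_0/\rho_1+T\mu_0/S\ls\rho_1^{0.04}.
\]
What is left is $\re\int\ja{\cV Qg,Qg}\,dt$. By the proof of
Lemma~\ref{lem:gain}(iii) it is
$\lap r^{-1}(\mu_0+T^{-1/3})\ls\rho_1^c$. This completes the improvement
of \eqref{bW}.

\subsection{Pointwise bounds}
Write $f(t,\xi)=e^{it\omega(\xi)}\hat w(t,\xi)$, so that
$|\partial_\xi f|=|\widehat{Jw}|$.

\emph{The value at $\xi_0$.}
Let $R=T^{-1/8}$. We have
\[
(1-P_R)w=t^{-1}\,\frac{1-P_R}{v_0-\omega'(D_y)}\,\big(Jw-(y-v_0t)w\big),
\]
and the multiplier has a kernel of mass $O(R^{-2})$ at scale $1/R$.
Using \eqref{bP} for $P_Rw$, we deduce
$|w|\lap T^{-1/2-\theta/8}\ja{(y-v_0t)/T^{2/3}}$.

Let $f_T(t)$ be a smooth average of $f(t,\cdot)$ over
$|\xi-\xi_0|\ls T^{-1/3}$. It is the pairing of $w$ with a free wave
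bounded by $\ja{(y-v_0t)/T^{1/3}}^{-10}$ on the slab. By
Lemma~\ref{lem:nf}, $f_T$ varies on the slab by
$\lap(\eps_1^3+|\beta_2|)T^{-1/6-3\theta/8}$. By the improved
\eqref{bW}, it differs from $f(t,\xi_0)$ by
$O(\eps T^{-1/6-2\theta/5+\delta_2})$. Since $f(t,\xi_0)\to0$ as
$t\to\infty$, summing over the later slabs gives
\begin{equation}\label{vanish}
|f(t,\xi_0)|\ls\eps\ja t^{-1/6-\theta/3}.
\end{equation}
Alternatively, \eqref{g} shows that $\partial_\xi f$ varies on the slab
by $\lap\eps_1^3+|\beta_2|$ in $L^2$. Using this in place of \eqref{bW}
gives
\begin{equation}\label{tail}
|f(t,\xi_0)|\ls(\eps_1^3+|\beta_2|)\,t^{-1/7}\qquad(t\ge1).
\end{equation}

\emph{Almost conservation of $|f|$.}
Let $a(\xi)$ be either $1$ or a real bump function of width $d$ and
integral $1$. We compute the change of $\int a|f|^2d\xi$ on a slab from
Lemma~\ref{lem:nf}. In the resonant cubic term, apply
Lemma~\ref{lem:gain}(iii) where $|\xi_1-\xi_2|\ls\mu$. On the rest,
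apply it with the indices $1$ and $3$ exchanged where
$|\xi_3-\xi_2|\ls\mu^2$. On what remains, apply \eqref{loj} and
Lemma~\ref{lem:geo}(ii). All the other terms gain $T^{-1/2}$. The change
is therefore $\lap d^{-2}(\mu+\mu^{-C}T^{-1/3})$, with $d=1$ if $a=1$.
We take for $\mu$ a small negative power of $T$.

With $a=1$, this and \eqref{beta} prove the last claim of
Proposition~\ref{prop:apriori}. For a bump centered at $\xi$, the
improved \eqref{bN} and \eqref{bJ} show that $\int a|f|^2$ differs from
$|f(t,\xi)|^2$ by $\lap\eps^2d^{1/2}$. Taking $d=\mu^{1/4}$ and summing,
\begin{equation}\label{cons}
\big||f(t',\xi)|^2-|f(t,\xi)|^2\big|\ls\eps^2t^{-c}\qquad(t'\ge t\ge1).
\end{equation}

We claim that
\begin{equation}\label{Z}
|f(t,\xi)|\ls\eps\ja\xi^{-s-1}
(\mathrm d(\xi)+\ja t^{-1/3})^{1/2+\theta}.
\end{equation}
Let $t_\xi=(\ja\xi/\mathrm d(\xi))^{C_1}$, with $C_1$ large in terms of
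$s$. For $t\le t_\xi$ the claim follows from \eqref{vanish} and the
improved \eqref{bW} near $\pm\xi_0$, since $C_1\delta_2\le\theta/5$.
Elsewhere it follows by interpolating between the improved \eqref{bN}
and \eqref{bJ}. For $t\ge t_\xi$ it then follows from \eqref{cons}. In
particular \eqref{bZ} is improved.

\emph{Decay.}
If $F$ is supported in an interval on which $|\omega''|\gtrsim\varrho$,
then
\begin{equation}\label{vdc}
\Big|\int e^{i(\xi y-t\omega)}F\,d\xi\Big|
\ls(t\varrho)^{-1/2}\n F_{L^\infty}+(t\varrho)^{-3/4}\n{F'}_{L^2}.
\end{equation}
To see this, integrate by parts outside an interval of length
$(t\varrho)^{-1/2}$ around the point where $|y-t\omega'|$ is smallest.
For the part of $w$ with $\mathrm d(\xi)\asymp r\ge t^{-1/3}$ and $\xi$
bounded, this gives
\[
\eps t^{-1/2}\big(r^\theta+(tr^3)^{-1/4}r^{6\theta/5}t^{\delta_2}\big)
\ls\eps t^{-1/2}r^\theta .
\]
The part with $\mathrm d(\xi)\ls t^{-1/3}$ is $O(\eps t^{-1/2-\theta/3})$
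by integrating \eqref{Z}. For $1\ll|\xi|\asymp\lambda\le t^{\delta_0}$
we take $\varrho=\lambda^{-3/2}$ and obtain
$O(\eps\lambda^{-s}t^{-1/2})$. At frequencies below $t^{\delta_0}$, the
part of $w$ with $|k_x|\gg\ja\xi$ is controlled by $Lw$, and
$\cB(U,U)\lap\eps_1^2t^{-1}$. Higher frequencies, and bounded $t$, are
covered by the improved \eqref{bN}. This improves \eqref{bP} and
completes the proof of Proposition~\ref{prop:apriori}. \qed

\section{The control}\label{sec:control}

\begin{proof}[Proof of Proposition~\ref{prop:control}]
Let $i\mathfrak m(\xi_1,\xi_2,\xi_3)$ be the symbol, at $k_j=k(\xi_j)$,
of the resonant cubic Taylor term of $Lw$ for the untruncated equation
\eqref{scalar}. We show in the appendix that $\mathfrak m$ is real and
locally Lipschitz, and that
\begin{equation}\label{stokes}
\mathfrak m(\xi_0,\xi_0,\xi_0)\ne0 .
\end{equation}
With $\xi_2=\xi_1+\xi_3-\xi_0$, define
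\[
\cC(b)=-\pi\iint\delta(\Phi)\,\mathfrak m\,
b(\xi_1)b(\xi_2)b(\xi_3)\,d\xi_1d\xi_3 .
\]
By Lemma~\ref{lem:geo}(ii), $\nabla\Phi=(v_2-v_1,v_2-v_3)$ vanishes on
$\{\Phi=0\}$ only at the caustic triple. Away from that point,
$\delta(\Phi)$ is a locally finite positive measure.

By symmetry $f(0,\xi_0)$ is real. As $\eps\to0$, the function $w/\eps$
converges to the free wave with transform $e^{-it\omega}b$, locally in
$t$, and obeys the uniform bounds \eqref{boot}. Integrating the equation
for $w$ up to a fixed time $t\ge1$ therefore gives
\[
\im f(t,\xi_0)=\beta_2+\eps^3\iint\frac{\sin t\Phi}\Phi\,\mathfrak m\,
b(\xi_1)b(\xi_2)b(\xi_3)\,d\xi_1d\xi_3+\eps^3e(t)+o(\eps^3+|\beta_2|),
\]
where $e(t)$ is the sum of the analogous nonresonant integrals. As
$t\to\infty$, the displayed integral tends to $-\cC(b)$, and $e(t)\to0$
by the Riemann--Lebesgue lemma. Using \eqref{tail}, and letting first
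$\eps\to0$ and then $t\to\infty$, we obtain
$\beta_2=\eps^3\cC(b)+o(\eps^3)$.

Now let $r$ be small, and in particular such that $b=0$ where
$\mathrm d\le2r$. Choose $b_j\in\mathcal D$ with $0\le b_j\le1$,
supported in $\{\mathrm d<r\}$ and equal to $1$ on
$\{1/j\le\mathrm d\le r/2\}$. The mixed terms in $\cC(b\pm b_j)$ stay
away from the caustic triple, so
\[
\cC(b\pm b_j)=\pm\cC(b_j)+O(1)\qquad\text{as }j\to\infty .
\]
In $\cC(b_j)$, either all three frequencies are near $\xi_0$, or $\xi_2$
and one other are near $-\xi_0$. In the second case $\Phi=0$ forces
these two to be equal. The remaining frequency is then $\xi_0$, where
$b_j$ vanishes. In the first case $\mathfrak m$ has a fixed sign and is
bounded away from zero, by \eqref{stokes}. By Lemma~\ref{lem:geo}(v),
$\{\Phi=0\}$ contains a curve with
$\zeta_2=u\sim-2\gamma\zeta_1^2/(3\alpha)$. No $\zeta_j$ vanishes on it
except at the origin, and $\delta(\Phi)$ is comparable there to
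$d\zeta_1/\zeta_1^2$. Hence $|\cC(b_j)|\to\infty$. Since
$\n{b_j}_1\le4r$, we can take $b'=b_j$ with $j$ large.
\end{proof}

\appendix
\section{The scalar equation}\label{sec:app}

Here we prove Proposition~\ref{prop:red}, Lemma~\ref{lem:exp} and
\eqref{stokes}.

\emph{Flattening.}
Put $z=Z+\chi(2Z)\eta(X)$ for $Z\le0$. Let $\tilde\varphi(X,Z)$ be the
transformed potential, $H=\nabla_{X,Z}\tilde\varphi$, and
$\psi=\tilde\varphi|_{Z=0}$. Laplace's equation becomes
$\operatorname{div}(H+AH)=0$. The matrix $A$ is analytic in
$(\eta,\nabla\eta)$, vanishes with them, and is supported in $Z\ge-1$.
Writing $AH=(F_h,F_3)$, we have
\begin{equation}\label{green}
\tilde\varphi=e^{Z|D|}\psi
+\int_{-1}^0(\Gamma\operatorname{div}F_h-\partial_{Z'}\Gamma\,F_3)\,dZ',
\qquad\Gamma=\frac{e^{-|Z-Z'||D|}-e^{(Z+Z')|D|}}{2|D|}.
\end{equation}
At $Z=0$ let $B=H_3$ and $V=\nabla\psi-B\nabla\eta$. The two boundary
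conditions are equivalent to
\begin{equation}\label{zcs}
\eta_x-|D|\psi=n_1,\qquad\psi_x+\eta=n_2,
\end{equation}
where
\[
n_1=\int_{-1}^0e^{Z|D|}(|D|F_3-\operatorname{div}F_h)\,dZ,\qquad
n_2=\tfrac12(1+|\nabla\eta|^2)B^2-\tfrac12|\nabla\psi|^2 .
\]
Here $|D|\psi+n_1$ is the conormal derivative
$\mathcal G=(1+|\nabla\eta|^2)B-\nabla\eta\cdot\nabla\psi$.

\emph{Definition of $\cN$.}
Let $\Pi(k)$ be a smooth radial cutoff, equal to $1$ for $|k|\le0.8$ and
supported in $|k|<0.9$. Let $(\eta_\flat,\psi_\flat)$ solve \eqref{zcs}
with right-hand side $\Pi(D)(n_1,n_2)$, that is,
\[
\hat\psi_\flat=\Pi\,\frac{\hat n_1-ik_x\hat n_2}{k_x^2-|k|},\qquad
\hat\eta_\flat=\Pi\hat n_2-ik_x\hat\psi_\flat .
\]
Put
\begin{gather*}
a=1+B_x+V\cdot\nabla B,\qquad
l=\big((1+|\nabla\eta|^2)|k|^2-(\nabla\eta\cdot k)^2\big)^{1/2},\\
\mathcal T=\Lambda(D)^{-1}+T_{\sqrt{a/l}-|k|^{-1/2}} .
\end{gather*}
Given $U$, we impose \eqref{green} together with
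\begin{equation}\label{ansatz}
\eta=\re U+\eta_\flat,\qquad\psi=(1-\Pi(2D))\psi_\sharp+\psi_\flat,\qquad
\psi_\sharp=\mathcal T\im U+T_B\re U .
\end{equation}
This is a closed equation for $Y=(\eta,\nabla\eta,H)$ on $-1\le Z\le0$,
\begin{equation}\label{Y}
Y=\cK_0U+(\cK_1+\cK_2)\cQ(U,Y),\qquad
\cQ=(AH,\ n_2,\ \psi_\sharp-\Lambda(D)^{-1}\im U),
\end{equation}
in which $\cQ$ is at least quadratic. The operators $\cK_0$ and $\cK_1$
have symbols which are smooth in $k$. At frequency $\lambda$, the part
coming from the integral in \eqref{green} consists of a local term and
kernels of mass $O(\lambda e^{-c\lambda|Z-Z'|})$. It therefore loses no
derivatives when all norms are taken uniformly in $Z$. The symbols of
$\cK_2$ are compactly supported and satisfy
$|\partial^\alpha m|\ls|k|^{1-|\alpha|}$. This is because $\hat n_1$
contains a factor of size $|k|$, and $|k|-k_x^2\ge|k|/10$ on the support
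of $\Pi$. Their kernels are thus $O(\ja X^{-3})$, and $\cK_2$ is bounded
on the spaces $E$ with decay index in $[0,2)$ and the spaces $F$ with
decay index in $(0,2)$.

By the product rules and the contraction principle, \eqref{Y} has a
unique solution of size $O(\eps_1)$ in
$E^{s-1}_{1/2}\cap F^{N-1}_{-\delta_0}$. The same argument works with
fewer derivatives, with no weight, or with the weight $\ja X^{1/2}$. The
operator $\mathcal T$ preserves real functions and is invertible by a
Neumann series. Define the real residuals
\[
\mathcal E_1=\partial_x\re U-\Lambda(D)^2\psi_\sharp-(1-\Pi(D))n_1,\qquad
\mathcal E_2=\partial_x\psi_\sharp+\re U-(1-\Pi(D))n_2,
\]
and define $\cN$ by
\begin{equation}\label{defN}
(\partial_x+i\Lambda(D))U-\cN(U)
=\mathcal E_1+i\mathcal T^{-1}(\mathcal E_2-T_B\mathcal E_1).
\end{equation}

\emph{Proof of Proposition~\ref{prop:red}(a) and (c).}
The linear terms in \eqref{defN} cancel. Thus $\cN$ is built from $U$
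and $Y$ by products, paraproducts, analytic functions, smooth
multipliers and integration in $Z$, and is at least quadratic. Placing
two factors in the spaces $F$ gives \eqref{L1}. The other claims in (c)
follow from the contraction argument and from the symmetries
$(\eta,\psi)\mapsto(\eta,\psi)(x,-y)$ and
$(\eta,\psi)\mapsto(\eta,-\psi)(-x,y)$.

If \eqref{scalar} holds, then $\mathcal E_1=\mathcal E_2=0$. Since
$\Lambda^2>k_x^2$ for $|k|<1$, the spectra of $\re U$ and $\psi_\sharp$
avoid $|k|<0.8$. The cutoff in \eqref{ansatz} can then be dropped and
$\Lambda(D)^2$ replaced by $|D|$, which gives \eqref{zcs}. Under the
hypothesis of (a), $Y=O(\eps_1\ja X^{-1/2})$ and
$\cQ=O(\eps_1^2\ja X^{-1})$. The kernels defining $\psi_\flat$ are
$O(\ja X^{-2})$. Hence $\tilde\varphi$ and $H$ are
$O(\eps_1\ja X^{-1/2})$ in the strip. Below the strip they are Poisson
integrals of their traces, and \eqref{decay} follows. Regularity in $Z$
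follows from the elliptic equation.

\emph{Proof of Proposition~\ref{prop:red}(b).}
We follow \cite{AM,ABZ}, keeping track of the weights. Say that a
function of $U$ \emph{has regularity} $N'$ if its linear part, its
quadratic part and the rest are $O(\eps_1^j)$ in
$F^{N'}_{(j-1)/2-\delta_0}\cap E^{s-C}_{j/2}$ for $j=1,2,3$
respectively. By \eqref{Y}, $Y$ has regularity $N-1$. The remainders in
the paradifferential calculus are multilinear or analytic in their
arguments, so its rules respect this notion. Functions of bounded
frequency have every regularity, and we discard the low frequencies of
$\tilde\varphi$ and $\psi$.

For $Z\ge-1/2$ the potential satisfies
\[
(1+|\nabla\eta|^2)\tilde\varphi_{ZZ}
-2\nabla\eta\cdot\nabla\tilde\varphi_Z+\Delta_X\tilde\varphi
-\Delta\eta\,\tilde\varphi_Z=0 .
\]
After paralinearization, the only term in which $\eta$ contributes with
regularity below $N-1$ is $T_{\tilde\varphi_Z}\Delta\eta$. It is removed
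by passing to $u=\tilde\varphi-T_{\tilde\varphi_Z}\eta$. With
$A_\pm=(i\nabla\eta\cdot k\pm l)/(1+|\nabla\eta|^2)$, it follows that
$(\partial_Z-T_{A_-})(\partial_Z-T_{A_+})u$ has regularity $N-1$. The
forward solution operator of $\partial_Z+|D|$ gains one derivative at
high frequencies, and $A_-+|k|$ is a small symbol of order one. After a
cutoff in $Z$, a Neumann series shows that $(\partial_Z-T_{A_+})u$ has
regularity $N$ for $Z\ge-1/4$.

At $Z=0$ we have $u=\Psi:=\mathcal T\im U$ up to bounded frequencies.
Paralinearizing $\mathcal G$, and $n_2$ as a function of
$(\nabla\psi,\mathcal G,\nabla\eta)$, we get
\begin{alignat*}{2}
\mathcal G&=T_l\Psi-T_V\cdot\nabla\eta
&\quad&\text{modulo regularity }N,\\
-n_2&=T_V\cdot\nabla\psi-T_B\mathcal G-T_{BV}\cdot\nabla\eta
&&\text{modulo regularity }N+1 .
\end{alignat*}
Consequently
\begin{alignat*}{2}
\mathcal E_1&=(\partial_x+T_V\cdot\nabla)\re U-T_l\Psi
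&\quad&\text{modulo regularity }N,\\
\mathcal E_2-T_B\mathcal E_1&=(\partial_x+T_V\cdot\nabla)\Psi+T_a\re U
&&\text{modulo regularity }N+\tfrac12 .
\end{alignat*}
By the symbolic calculus, $\cN+iT_\sigma U$ has regularity $N$, where
\[
\sigma=V\cdot k+\sqrt{al}-|k|^{1/2}.
\]
The operator $\cK_2$ enters neither $\sigma_1$ nor the quadratic part
$R_2$ of $\cN+iT_\sigma U$. The quadratic part of $n_1$ is
$-|D|(\eta|D|\psi)-\operatorname{div}(\eta\nabla\psi)$. Thus $R_2$ is a
finite sum of products and paraproducts composed with smooth classical
multipliers. Its symbols have expansions in half-integer powers of the
larger input frequency, with coefficients polynomially bounded in the
smaller. Since $R_2$ loses no derivatives, no positive power occurs.
This proves (b).

\emph{Proof of Lemma~\ref{lem:exp}.}
Put $\ell=\chi(T^{3/5}|D|)\cK_2\cQ$. The kernel of this multiplier is
$O(T^{-9/5}\ja{T^{-3/5}X}^{-3})$, and $\cQ=O(\eps_1^2\ja x^{-1})$. This
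gives the stated bounds for $\ell$ on the slab, and similarly
$\n{(1+|y|/T)\ell}_2\ls\eps_1^2T^{-1}$. The rest of $\cK_2$ has kernels
which are $O(\ja X^{-3})$ and decay rapidly beyond distance $T^{3/5}$.
Their moments of orders $0$, $1$ and $2$ are $O(1)$, $O(\log T)$ and
$O(T^{3/5})$.

Regard $\ell$ as given, and substitute \eqref{Y} into itself and into
\eqref{defN} finitely many times, expanding the analytic functions and
$\mathcal T^{-1}$. All operators that occur are now local at scale
$T^{3/5}$, and only a fixed number of derivatives is lost. Terms with
six or more factors $U$ or $Y$ are $O(T^{-5/2+\delta_0})$ in the
weighted $L^2$ norm. Terms with $\ell$ and two more factors, or with two
factors $\ell$, are $O(T^{-21/10+\delta_0})$. The remaining terms are
those listed in the lemma, once their inputs are cut off at frequency
$T^{\delta_0}$. This cutoff costs $O(T^{-10})$ because
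$N\gg1/\delta_0$. Every step respects the symmetry
$U\mapsto\bar U(-X)$, with which $\cN$ anticommutes, so the symbols are
imaginary. Without the splitting of $\cK_2$, the same expansion shows
that $\mathfrak m$ is real and locally Lipschitz.

\emph{Proof of \eqref{stokes}.}
The construction also applies to small periodic $U$, with $\psi_\flat$
chosen to have mean zero. Suppose that
$\mathfrak m(\xi_0,\xi_0,\xi_0)=0$, and put $k_0=k(\xi_0)$. For
$w=\epsilon e^{ik_0\cdot X}$, the cubic terms of the normal form then
contain only the harmonics $-k_0$ and $\pm3k_0$. By
Lemma~\ref{lem:geo}(i) they can be removed by an $O(\epsilon^3)$
correction to $w$. Inverting the normal form to third order, we obtain a
periodic wave which depends only on $k_0\cdot X$ and $z$, is at rest at
infinite depth, and solves \eqref{zcs} up to $O(\epsilon^4)$. Its
surface is $\epsilon\cos(k_0\cdot X)+O(\epsilon^2)$. Its speed normal to
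the crests is $c_0=\omega_0/|k_0|$, so that $c_0^2|k_0|=1$. This
contradicts the third-order solvability condition of Stokes
\cite{Stokes}, which requires
$c_0^2|k_0|=1+\epsilon^2|k_0|^2+O(\epsilon^3)$. \qed

\end{document}
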